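\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\clX}{\mathcal X}
\newcommand{\clL}{\mathcal L}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\Id}{\mathbf 1}
\newcommand{\ddt}{\tfrac{\rmd}{\rmd t}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[Exponential mixing on the whole line]{Exponential mixing on the whole line for Ginzburg--Landau equations with coloured noise}
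\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schl\"ogl equation and the weakly dispersive complex Ginzburg--Landau equation on the real line are shown to have exactly one invariant measure under a white-in-time noise of any prescribed intensity, provided its spatial correlation length is short enough. The noise may be smooth and homogeneous in space. It may also consist of finitely many Brownian motions per unit length, acting on an arbitrarily small fraction of the line. The convergence is exponential and uniform over all locally square integrable initial states. The proof couples two solutions through a feedback whose size is bounded independently of the tracked trajectory.
\end{abstract}

\maketitle

\section{Introduction}
We study, for $t\ge0$ and $x\in\R$, the randomly forced parabolic system
\begin{equation}\label{sys}
\rmd y=\bigl(Ay_{xx}+f(y)\bigr)\rmd t+\sigma Q\,\rmd W,\qquad
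y(0)=y_0\in\clX\coloneqq L^2_{\rm loc}(\R,\R^n).
\end{equation}
Here $\sigma>0$, $\dot W$ is an $\R^n$-valued space-time white noise, and $Q$ is an averaging operator of range $1/M$, described in section~\ref{sS:noise}. To specify the matrix $A\in\R^{n\times n}$ and the reaction term $f$, we fix $\nu>0$ and a polynomial $V\colon\R^n\to\R$ of degree four such that
\begin{equation}\label{V}
\nabla^2V(a)\ge(c_V|a|^2-C_V)\Id\quad\text{for all }a\in\R^n,\qquad c_V>0.
\end{equation}
We call $(A,f)$ \emph{$\varepsilon$-close} to $(\nu\Id,-\nabla V)$ if $|A-\nu\Id|\le\varepsilon$ and $f+\nabla V$ is a polynomial map of degree at most three with coefficients in $[-\varepsilon,\varepsilon]$.

Two models are of particular interest. The Schl\"ogl model, which includes the Allen--Cahn equation, has $n=1$, $\varepsilon=0$, and $f(y)=-(y-\zeta_1)(y-\zeta_2)(y-\zeta_3)$ with arbitrary real $\zeta_i$. The complex Ginzburg--Landau equation has $\R^2=\mathbb C$, $A=\nu(1+\mathrm i\alpha)$, and $f(y)=y-(1+\mathrm i\beta)|y|^2y$, so that $\varepsilon$ is of the order of $|\alpha|+|\beta|$.

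The question is whether \eqref{sys} forgets its initial state. For Ginzburg--Landau equations on the line with spatially smooth noise, invariant measures were constructed by Eckmann and Hairer~\cite{EH} and by Rougemont~\cite{Ro}. As far as we know, their uniqueness has remained open. Without noise there are several stable states. On a bounded interval a large fluctuation eventually carries the solution from one of them to another, but on the line there is no such global event. Moreover, when $Q\ne\Id$ the Gibbs measure is no longer invariant, and no formula for an invariant measure is available.

Our starting point is an idea of Azmi, Kunisch, and Rodrigues~\cite{AKR} for the deterministic Schl\"ogl equation in a bounded domain. The cubic term brings the difference of \emph{any} two solutions into a fixed ball in a fixed time, whatever the common external force. Inside that ball, a feedback acting through many small actuators is bounded and makes the difference decay. Thus any trajectory can be tracked with a control whose size does not depend on that trajectory. We localize this mechanism in space and use the control as a shift of the noise. The price of coupling two solutions then depends only on the length of the set where they differ.

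\subsection{Exponential mixing in infinite volume}
We divide the line into the \emph{cells} $I_k=[k,k+1)$, $k\in\Z$, and write $|y|_k\coloneqq|y|_{L^2(I_k)}$. For a union of cells $S$, of length $|S|$, we set
\[
d_S(y,y')\coloneqq\sum_{I_k\subseteq S}\min\{1,|y-y'|_k\},\qquad d\coloneqq d_\R .
\]
For $0<|S|<\infty$, let $\clL_S$ be the set of functions $\Phi\colon\clX\to\R$ with $|\Phi(y)-\Phi(y')|\le d_S(y,y')$. The transition semigroup of \eqref{sys} is denoted by $P_t\Phi(y_0)\coloneqq\E\Phi(y(t))$.

\begin{definition}
System \eqref{sys} is \emph{exponentially mixing} if there are $C,\gamma>0$ such that
\begin{equation}\label{mix}
|P_t\Phi(y_0)-P_t\Phi(y_0')|\le C|S|\rme^{-\gamma t}
\end{equation}
for all finite unions of cells $S$, all $\Phi\in\clL_S$, all $y_0,y_0'\in\clX$, and all $t\ge0$.
\end{definition}

No condition is imposed on the growth of the initial states at infinity.

\subsection{The families of noises}\label{sS:noise}
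We fix $\Lambda\ge1$. For $M\ge1$, we say that $Q$ has \emph{resolution} $M$ if $Q\varphi(x)=\int q(x,\xi)\varphi(\xi)\,\rmd\xi$, with a real measurable kernel satisfying
\begin{equation}\label{Q}
|q(x,\xi)|\le\Lambda M\,1_{\{|x-\xi|\le1/M\}},\qquad\int q(x,\xi)\,\rmd x=1\quad\text{for all }\xi.
\end{equation}
The identity operator is assigned the resolution $M=\infty$.

\begin{example}[Homogeneous noise]\label{Ex:conv}
Take $q(x,\xi)=Mq_0(M(x-\xi))$, with $q_0\in C_c^\infty(-1,1)$ of integral one. The noise is smooth in space and its law is translation invariant.
\end{example}

\begin{example}[Indicator actuators]
Let $\vartheta\in(0,1]$, and let $\omega_j$ be the interval of length $\vartheta/M$ centred in $[\frac jM,\frac{j+1}M)$. This is the placement used in~\cite{AKR}. The kernel $q(x,\xi)=\frac M\vartheta\sum_j1_{\omega_j}(x)1_{[j,j+1)}(M\xi)$ satisfies \eqref{Q} with $\Lambda=1/\vartheta$, and
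\[
Q\,\rmd W=\tfrac{\sqrt M}{\vartheta}\sum_{j\in\Z}1_{\omega_j}\,\rmd B_j
\]
with independent standard Brownian motions $B_j$. Only a fraction $\vartheta$ of the line is forced.
\end{example}

\subsection{The main mixing result and the coupling strategy}
The result reads as follows; the complete statement is Theorem~\ref{T:main}.

\smallskip\noindent
{\bf Main Result.} \textit{For every $\nu>0$, every $V$ as in \eqref{V}, and every intensity $\sigma>0$, system \eqref{sys} has a unique invariant measure and is exponentially mixing, provided $M$ is large enough and $\varepsilon$ is small enough.}

\smallskip
For $M=\infty$ and $\varepsilon=0$ the system is reversible, and mixing follows from a logarithmic Sobolev inequality. The difficulty is to leave that case. The laws of the two dynamics are mutually singular. They are close only in a weak sense, in bounded windows and over bounded times. By itself this shows that all invariant measures are close to each other, but not that they are equal.

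Suppose that two states differ in an interval of length at most $L$. The bounded feedback couples them with a probability that is too small, at best exponentially small in $L$. However, mixing in a bounded window lets us remove the discrepancy from the interval in a time $O(\log L)$, at the price of creating a new one in two layers of width $O(\log L)$ at its endpoints. Doing this once more leaves a discrepancy of total length $O(\log\log L)$. Now the feedback succeeds with probability $L^{-o(1)}$, while a failure lengthens the original interval only by $O(\log L)$. We can therefore make $\sqrt L$ attempts, and one of them is very likely to succeed. A single value of $L$ is enough, so the argument survives weak perturbations.

\begin{remark}\label{R:scope}
The thresholds for $M$ and $\varepsilon$ depend on $\sigma$. We do not prove uniqueness for an arbitrary correlation length with the other data fixed, nor for strong dispersion. A short correlation length can be traded for a weak nonlinearity. Indeed, for any $q_0$ as in Example~\ref{Ex:conv} and any $a\in\R$, the substitution $y(t,x)=M^{-1/2}u(M^2t,Mx)$ shows that
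\[
\rmd u=(u_{xx}+aM^{-2}u-M^{-3}|u|^2u)\,\rmd t+q_0*\rmd W
\]
is exponentially mixing for large $M$.
\end{remark}

\subsection{On earlier related work}
In bounded domains, mixing for Ginzburg--Landau equations with degenerate noise is well understood; see~\cite{Ha,Od} and, for noise localized in space, \cite{LXZ}. The use of a stabilizing control as a Girsanov shift belongs to that theory~\cite{Ha,GMR}, and inequality \eqref{asf} below is of the asymptotic strong Feller type introduced in~\cite{HM}. The rates in these works are not uniform in the size of the domain. Feedback through local averages also appears in~\cite{AT}.

On the line, Nersesyan and Zhao~\cite{NZ} prove exponential mixing for the linearly damped complex Ginzburg--Landau equation with a noise that decays in space. For homogeneous smooth noise there are uniqueness theorems for the Burgers equation~\cite{DGR}, which rely on its conservation law and comparison principle. For space-time white noise and gradient drift, see~\cite{Iw} on the line, and \cite{BDW,DHYZ} for the high-temperature regime in dimensions two and three. Our treatment of the white-noise case follows the route from logarithmic Sobolev inequalities to uniform convergence found by Holley and Stroock~\cite{HS} and Zegarlinski~\cite{Ze} for one-dimensional lattice systems. We claim no novelty for that route.

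The results closest to our perturbation argument concern attractive spin systems. Holley~\cite{Ho} showed that for such systems a sufficiently fast polynomial convergence improves to an exponential one. Crawford and De Roeck~\cite{CDR} showed that their exponential convergence persists under small perturbations. Both use the order-preserving coupling, which \eqref{sys} lacks in general when $n\ge2$. The relocation of the discrepancy described above replaces it. We have not met this device elsewhere.

\subsection{Outline and notation}
Section~\ref{S:mixing} contains the feedback coupling, a finite-time criterion for mixing, and the proof of the Main Result. Section~\ref{S:white} supplies the two facts about the white-noise limit which are needed to apply the criterion. The logarithmic Sobolev inequality is proved in the Appendix.

The letters $S$, $U$, $\Gamma$ denote unions of cells. For an integer $r\ge0$, the set $S^r$ is the union of the cells $I_j$ with $|j-k|\le r$ for some $I_k\subseteq S$, and $S^{\rm c}\coloneqq\R\setminus S$. The norm of $L^2(\R,\R^n)$ is $\|\cdot\|$. Relative entropy is $H(\cdot\,|\,\cdot)$, and the total variation distance takes values in $[0,1]$.

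For a bounded continuous $\Phi\colon\clX\to\R$, let $\Lip\Phi$ be its Lipschitz constant with respect to $d$, and let
\[
\osc_S\Phi\coloneqq\sup\{|\Phi(y)-\Phi(y')|:\ y=y'\text{ on }S^{\rm c}\}.
\]
We write $\osc_\ell\Phi$ for the supremum of $\osc_U\Phi$ over intervals $U$ of $\ell$ cells. Then $\osc_\ell\Phi\le\ell\Lip\Phi$, and
\begin{equation}\label{split}
|\Phi(y)-\Phi(y')|\le\osc_S\Phi+d_{S^{\rm c}}(y,y')\Lip\Phi\qquad\text{for all }y,y'\in\clX.
\end{equation}
Positive constants $C$ and $c$ may change from line to line. They never depend on $M$ or on the initial states.

\section{Exponential mixing}\label{S:mixing}

\begin{theorem}\label{T:main}
Let $\nu>0$, $\sigma>0$, $\Lambda\ge1$, and let $V$ satisfy \eqref{V}. There are positive constants $M_*$, $\varepsilon_*$, $C$, $\gamma$ with the following property. If $Q$ has resolution $M\ge M_*$ and $(A,f)$ is $\varepsilon_*$-close to $(\nu\Id,-\nabla V)$, then \eqref{sys} has a unique invariant probability measure $\pi$ on $\clX$. Moreover, for all finite $S,S'$, all $\Phi\in\clL_S$, $\Psi\in\clL_{S'}$, $y_0\in\clX$, and $t\ge0$,
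\begin{align}
|P_t\Phi(y_0)-\pi(\Phi)|&\le C|S|\rme^{-\gamma t},\label{main-time}\\
|\pi(\Phi\Psi)-\pi(\Phi)\pi(\Psi)|&\le C(|S|+|S'|)^2\rme^{-\gamma\dist(S,S')}.\label{main-space}
\end{align}
\end{theorem}

The proof is completed in section~\ref{sS:proof}. Until then we do not use closeness to a gradient system. We only assume that $f$ is continuous and that, for some $K\ge1$ and all $a,a'\in\R^n$,
\begin{equation}\label{K}
\begin{gathered}
Aa\cdot a\ge K^{-1}|a|^2,\qquad |A|\le K,\qquad |f(a)|\le K(1+|a|^3),\\
(f(a)-f(a'))\cdot(a-a')\le K|a-a'|^2-K^{-1}|a-a'|^4 .
\end{gathered}
\end{equation}
By \eqref{V} and the inequality $\int_0^1|a'+s(a-a')|^2\rmd s\ge\frac1{12}|a-a'|^2$, there are $\varepsilon_0\in(0,1]$ and $K$ such that \eqref{K} holds for all $\varepsilon_0$-close pairs. Unless stated otherwise, constants in sections~\ref{sS:sol}--\ref{sS:crit} depend only on $(n,K,\Lambda,\sigma)$.

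\subsection{On the notion of solution}\label{sS:sol}
By Schur's test, $Q$ has norm at most $2\Lambda$ in $L^2$. Hence the stochastic convolution
\[
Z(t)\coloneqq\sigma\int_0^t\rme^{(t-s)A\partial_x^2}Q\,\rmd W(s)
\]
obeys the same variance bounds as for white noise. It is a continuous Gaussian field with $\E|Z(t,x)|^2\le C\sqrt t$. A solution of \eqref{sys} is a function $y=v+Z$ such that, for every $T>0$,
\begin{equation}\label{class}
v\in C([0,T],L^2_{\rm loc})\cap L^2((0,T),W^{1,2}_{\rm loc})\cap L^4((0,T),L^4_{\rm loc})
\end{equation}
and $v_t=Av_{xx}+f(v+Z)$, $v(0)=y_0$.

Existence and uniqueness follow from the deterministic estimates of the next subsection, in the manner of~\cite{Br}. On $(-N,N)$, with Dirichlet conditions for $v$, a solution exists by the theory of monotone operators~\cite{Li}. By Lemma~\ref{L:error}, these solutions form a Cauchy sequence in the first space in \eqref{class}, and by \eqref{energy} also in the other two. The same lemma gives uniqueness and continuous dependence on $y_0$. Therefore $P_t$ is a Markov semigroup that preserves bounded continuous functions on the Polish space $\clX$.

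\subsection{Bounds for the error between two solutions}
We call $z$ an \emph{error off} $S$ if $z(t)\in\clX$ and if, in the interior of $S^{\rm c}$, it has the regularity \eqref{class} and solves
\[
z_t=Az_{xx}+f(y+z)-f(y)
\]
for some $y$ that is locally in $L^4$. Let $\varphi$ be Lipschitz, with compact support in that interior. Testing with $\varphi^2z$ and using \eqref{K} and Young's inequality, we obtain
\begin{equation}\label{energy}
\tfrac12\ddt\|\varphi z\|^2+\tfrac1{2K}\|\varphi z_x\|^2+\tfrac1K\int\varphi^2|z|^4\le K\|\varphi z\|^2+2K^3\|\varphi'z\|^2 .
\end{equation}
By truncation, the time-integrated form of \eqref{energy} extends to weights with $|\varphi|+|\varphi'|\le C\rme^{-|x|}$, as long as the norms $|z(t)|_k$ are uniformly bounded on the cells where $\varphi\not\equiv0$.

\begin{lemma}\label{L:error}
There are $C$ and an integer $b\ge1$ such that the following holds. Let $z$ be an error off $S$. Put $m_k=1$ if $I_k\subseteq S$, and $m_k=\min\{1,|z(0)|_k\}$ otherwise. Then
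\begin{equation}\label{spread}
\min\{1,|z(t)|_j\}\le C\rme^{bt}\sum_{k\in\Z}\rme^{-|j-k|}m_k,\qquad j\in\Z,\quad t\ge0.
\end{equation}
If $S=\emptyset$ and $t\ge1$, the left-hand side can be replaced by $|z(t)|_j$.
\end{lemma}

\begin{proof}
We first localize the absorbing estimate of~\cite{AKR}. Let $I_k\not\subseteq S^2$ and $\chi=(1-\dist(\cdot,I_k))_+$, and take $\varphi=\chi^2$ in \eqref{energy}. The right-hand side is at most $C\int\chi^2|z|^2$, and
\[
e(t)\coloneqq\int\chi^4|z|^2\le\int\chi^2|z|^2\le\Bigl(3\int\chi^4|z|^4\Bigr)^{1/2}.
\]
Hence $\dot e\le C-ce^2$, which gives
\begin{equation}\label{absorb}
|z(t)|_k^2\le C\bigl(1+\min\{t^{-1},e(0)\}\bigr).
\end{equation}

Let $\Gamma$ be the union of the cells with $m_k=1$, so that $S\subseteq\Gamma$. On cells outside $\Gamma^2$ we have $e(0)\le3$, and thus $|z(t)|_k\le C$ for all $t\ge0$. Now take $\varphi(x)=\rme^{-|x-j|}\min\{1,\dist(x,\Gamma^2)\}$. Since $|\varphi'|\le\varphi+\rme^{-|x-j|}1_{\Gamma^3\setminus\Gamma^2}$, inequality \eqref{energy} yields
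\[
\ddt\|\varphi z\|^2\le2b\|\varphi z\|^2+C\Sigma,\qquad\|\varphi z(0)\|^2\le C\Sigma,\qquad\Sigma\coloneqq\sum_k\rme^{-2|j-k|}m_k^2 .
\]
If $I_j\not\subseteq\Gamma^3$, Gronwall's inequality gives $|z(t)|_j\le C\rme^{bt}\Sigma^{1/2}$, and both claims follow. If $I_j\subseteq\Gamma^3$, the sum in \eqref{spread} is at least $\rme^{-3}$. Then the first claim is trivial and the second follows from \eqref{absorb}.
\end{proof}

The lemma is pathwise, so it applies to any coupling of two white noises, adapted or not. Suppose that two solutions $y,y'$ have the same initial state and the same white noise off $S_1$. Since $Q$ has range at most one, $y'-y$ is an error off $S_1^1$. The required regularity holds because the difference of the stochastic convolutions solves the homogeneous linear system there, with zero initial value, and so is smooth. Summing \eqref{spread}, we get
\begin{equation}\label{speed}
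d_{S_2}(y(t),y'(t))\le C\min\{|S_1|,|S_2|\}\,\rme^{bt-r}\qquad\text{if }S_2\cap S_1^r=\emptyset.
\end{equation}
With equal noises and arbitrary initial states, summing \eqref{spread} gives
\begin{equation}\label{lipgrowth}
\Lip P_t\Phi\le C\rme^{bt}\Lip\Phi .
\end{equation}

\subsection{A property of the noise operators}

\begin{lemma}\label{L:poinc}
If $Q$ has resolution $M$, then $\|Q^*z-z\|\le4\Lambda M^{-1}\|z_x\|$ for $z\in W^{1,2}(\R,\R^n)$. If $M\ge M_0\coloneqq8(K+1)\Lambda$ and $\lambda\coloneqq2(K+1)$, then for every $S$
\begin{equation}\label{poinc}
(K+1)\|1_Sz\|^2\le\lambda\|1_SQ^*z\|^2+\tfrac1{2K}\|z_x\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Q}, $|Q^*z(\xi)-z(\xi)|\le2\Lambda\int_{|x-\xi|\le1/M}|z_x|\,\rmd x$. Young's convolution inequality gives the first claim. For the second, use $\|1_Sz\|^2\le2\|1_SQ^*z\|^2+32\Lambda^2M^{-2}\|z_x\|^2$.
\end{proof}

\subsection{Coupling by a bounded feedback}

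\begin{lemma}\label{L:feed}
Let $M\ge M_0$. There are $C_1>0$ and an integer $C_2$ such that the following holds. Let $y_0,y_0'$ agree off an interval $U$ of $\ell$ cells, and let $\delta=d(y_0,y_0')$. Then, for every integer $s\ge2$ and every bounded continuous $\Phi$,
\[
|P_s\Phi(y_0)-P_s\Phi(y_0')|\le\theta(\delta)\osc_{\ell+C_2s}\Phi+C_2(\ell+s)\rme^{-s}\delta\Lip\Phi,
\qquad\theta(\delta)\coloneqq\bigl(1-\rme^{-C_1\delta^2}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
\emph{The controlled solution.} Let $S=U^r$, with $r$ to be chosen. Let $y$ be the solution with data $(y_0,W)$. Let $\widetilde y$ start at $y_0'$ and be driven by
\[
\widetilde W(t)=W(t)+\int_0^tu,\qquad u(t)\coloneqq-\tfrac\lambda\sigma\,1_{\{t>1\}}1_SQ^*z(t),\qquad z\coloneqq\widetilde y-y .
\]
For $t>1$ this means that
\begin{equation}\label{closed}
z_t=Az_{xx}+f(y+z)-f(y)-\lambda Q1_SQ^*z .
\end{equation}
The last term is a bounded linear operator which only involves the bounded set $S^1$. Thus \eqref{closed} has a unique adapted solution, by Picard iteration in that term. By \eqref{absorb}, the norms $|z(t)|_k$ are bounded for $k\in\Z$ and $t\in[1,s]$.

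Put $\rho(x)=\rme^{\dist(x,U)/2}$. No control acts up to time $1$, so the last claim of Lemma~\ref{L:error} gives $\|\rho z(1)\|\le C\delta$, however large $y_0-y_0'$ is. For a positive weight with $|\varphi'|\le\varphi$, the feedback adds at most $C\|\varphi z\|^2$ to the right-hand side of \eqref{energy}, by \eqref{Q} and Schur's test. We use $\varphi=\min\{\rho,N\rme^{-|x|}\}$ and let $N\to\infty$. This gives $\|\rho z(t)\|\le C\rme^{b_1t}\delta$, with an integer $b_1\ge b$ independent of $S$. We choose $r=2(b_1+1)s$ and obtain
\begin{equation}\label{tail}
\|1_{S^{\rm c}}z(t)\|\le\sum_{I_j\not\subseteq S}|z(t)|_j\le C\rme^{-r/2}\|\rho z(t)\|\le C\rme^{-s}\delta,\qquad1\le t\le s .
\end{equation}
In particular $z(t)\in L^2(\R,\R^n)$, and we may test \eqref{closed} with $z$. By \eqref{poinc},
\[
\tfrac12\ddt\|z\|^2\le-\tfrac1{2K}\|z_x\|^2+K\|z\|^2-\lambda\|1_SQ^*z\|^2\le-\|z\|^2+(K+1)\|1_{S^{\rm c}}z\|^2 .
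\]
With \eqref{tail}, it follows that $\|z(t)\|\le C\rme^{-t}\delta$ on $[1,s]$. Hence, almost surely,
\begin{equation}\label{cost}
\tfrac12\int_0^s\|u\|^2\,\rmd t\le C_1\delta^2,\qquad d(y(s),\widetilde y(s))\le C(\ell+s)\rme^{-s}\delta .
\end{equation}

\emph{The coupling.} By Girsanov's theorem, $H(\Law\widetilde W\,|\Law W)\le C_1\delta^2$ on $[0,s]$. The Bretagnolle--Huber inequality bounds total variation by $(1-\rme^{-H})^{1/2}$, so these two laws are at distance at most $\theta(\delta)$. They have the same marginal off $S$. We couple them maximally, conditionally on the noise off $S$. On an extended probability space this yields a white noise $W'$ with
\[
W'=\widetilde W=W\text{ off }S,\qquad\Prob(W'\ne\widetilde W)\le\theta(\delta).
\]
Let $y'$ be the solution with data $(y_0',W')$. If $W'=\widetilde W$, then $y'=\widetilde y$ and \eqref{cost} applies. In any case, \eqref{split} and \eqref{speed} give
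\[
|\Phi(y(s))-\Phi(y'(s))|\le\osc_{U^{2r}}\Phi+C(\ell+s)\rme^{-s}\Lip\Phi .
\]
We use this on the event $\{W'\ne\widetilde W\}$ and take expectations. Since $|U^{2r}|=\ell+4r$ and $\theta(\delta)\le\sqrt{C_1}\,\delta$, the lemma follows.
\end{proof}

Fix an integer $s_0\ge2$ with $C_2(1+s_0)\rme^{-s_0}\le\frac14$, and put $\ell_0=1+C_2s_0$. The Lipschitz constant of a continuous function on $\clX$ can be computed by changing one cell at a time. So the case $\ell=1$ of Lemma~\ref{L:feed} gives
\begin{equation}\label{asf}
\Lip P_{s_0}\Phi\le\sqrt{C_1}\,\osc_{\ell_0}\Phi+\tfrac14\Lip\Phi .
\end{equation}

\subsection{A finite-time criterion}\label{sS:crit}
We measure mixing at time $t$ by
\[
D(t)\coloneqq\sup\bigl\{|S|^{-2}|P_t\Phi(y_0)-P_t\Phi(y_0')|:\ 0<|S|<\infty,\ \Phi\in\clL_S,\ y_0,y_0'\in\clX\bigr\}\le1 .
\]
The next lemma moves a discrepancy from a set to a layer around it.

\begin{lemma}\label{L:move}
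Let $y_0,y_0'$ agree off a finite union of cells $S$. Let $t>0$, let $r\ge1$ be an integer, and let $\Gamma=S^{2r}\setminus S$. There are white noises $W,W'$ which coincide off $S^r$, such that the solutions with data $(y_0,W)$ and $(y_0',W')$ satisfy
\[
\E\,d_{\Gamma^{\rm c}}(y(t),y'(t))\le|S|^2D(t)+C|S^r|\rme^{bt-r}.
\]
\end{lemma}

\begin{proof}
By Kantorovich duality, the two laws at time $t$ have a coupling for which the mean of $d_S$ is at most $|S|^2D(t)$. Sampling each noise conditionally on the state it produces, we realize this coupling by a pair of white noises $(W_1,W_1')$. Let $W_2$ be a white noise independent of this pair. Define $(W,W')$ as $(W_1,W_1')$ on $S^r$ and as $(W_2,W_2)$ elsewhere. Both $W$ and $W'$ are white noises.

By \eqref{speed} with $S_1=(S^r)^{\rm c}$ and $S_2=S$, the replacement changes each solution by at most $C|S|\rme^{bt-r}$ in $d_S$. By \eqref{speed} with $S_1=S^r$ and $S_2=(S^{2r})^{\rm c}$, the cells outside $S^{2r}$ contribute at most $C|S^r|\rme^{bt-r}$.
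\end{proof}

\begin{theorem}\label{T:crit}
For all $C_0,\gamma_0>0$ there is an integer $T_*$, depending only on $(C_0,\gamma_0,n,K,\Lambda,\sigma)$, with the following property. Assume \eqref{K}, $M\ge M_0$, and
\begin{equation}\label{hyp}
D(t)\le C_0\rme^{-\gamma_0t}\qquad\text{for }t=1,\dots,T_* .
\end{equation}
Then \eqref{sys} is exponentially mixing, with constants that depend only on the same parameters.
\end{theorem}

\begin{proof}
Here constants may also depend on $(C_0,\gamma_0)$. For a large integer $L$, to be fixed in Step~3, set
\begin{align*}
T_1&=\lceil4\gamma_0^{-1}\log L\rceil,& r_1&=\lceil bT_1+3\log L\rceil,& T_3&=\lceil4\log L\rceil,\\
T_2&=\lceil3\gamma_0^{-1}\log r_1\rceil,& r_2&=\lceil bT_2+2\log r_1\rceil,& \tau&=T_1+T_2+T_3,
\end{align*}
and $T_*=T_1$. We have $r_1=O(\log L)$ and $r_2=O(\log\log L)$. We may assume that $T_2\le T_1$, $r_2\le r_1$, and $8r_1\le L$.

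Let $\Phi$ be bounded and continuous with $\Lip\Phi\le1$. For integers $t\ge0$ write $\Phi_t=P_t\Phi$ and $a_t=\Lip\Phi_t$, which is finite by \eqref{lipgrowth}. Let $t\ge\tau$, and let $U$ be an interval of $\ell\le L$ cells.

\emph{Step 1: first relocation.} The set $\Gamma_1=U^{2r_1}\setminus U$ consists of two intervals of $2r_1$ cells each. We apply Lemma~\ref{L:move} with $(U,T_1,r_1)$. By \eqref{hyp}, its right-hand side is at most $CL^{-2}$. Since $\Phi_t=P_{T_1}\Phi_{t-T_1}$, inequality \eqref{split} gives
\begin{equation}\label{step1}
\osc_U\Phi_t\le\osc_{\Gamma_1}\Phi_{t-T_1}+CL^{-2}a_{t-T_1}.
\end{equation}

\emph{Step 2: second relocation and feedback.} Let $y_0,y_0'$ agree off $\Gamma_1$. We apply Lemma~\ref{L:move} with $(\Gamma_1,T_2,r_2)$ and call $Y,Y'$ the two states at time $T_2$. The layer $\Gamma_1^{2r_2}\setminus\Gamma_1$ has at most $8r_2$ cells. Hence, for large $L$,
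\[
\E\,d(Y,Y')\le8r_2+16r_1^2D(T_2)+Cr_1\rme^{bT_2-r_2}\le8r_2+Cr_1^{-1}\le9r_2 .
\]
Let $Y''$ equal $Y'$ on $U^{4r_1}$ and $Y$ elsewhere. The initial states and the noises agree off $U^{3r_1}$, so \eqref{speed} gives $d(Y',Y'')\le CL^{-2}$.

The states $Y,Y''$ agree off an interval of $\ell+8r_1\le2L$ cells. Their distance $\delta=d(Y,Y'')$ satisfies $\delta\le2L$ and, by Markov's inequality, $\Prob(\delta\le18r_2)\ge\frac12$. Since $\theta(\delta)\le1-\frac12\rme^{-C_1\delta^2}$, we find, for large $L$,
\[
\E\,\theta(\delta)\le1-\tfrac14\rme^{-C_1(18r_2)^2}\le1-L^{-1/4}.
\]
Now
\[
\Phi_{t-T_1}(y_0)-\Phi_{t-T_1}(y_0')=\E\bigl[P_{T_3}\Phi_{t-\tau}(Y)-P_{T_3}\Phi_{t-\tau}(Y')\bigr].
\]
Replacing $Y'$ by $Y''$ costs at most $CL^{-2}a_{t-\tau+T_3}$. We then apply Lemma~\ref{L:feed} to $(Y,Y'')$ with $s=T_3$. The coefficient of the Lipschitz term there is at most $C_2(2L+T_3)\rme^{-T_3}2L\le CL^{-2}$. Together with \eqref{step1}, and with $R\coloneqq8r_1+C_2T_3=O(\log L)$, this yields
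\begin{equation}\label{round}
\osc_\ell\Phi_t\le(1-L^{-1/4})\osc_{\ell+R}\Phi_{t-\tau}+CL^{-2}\max_{t-\tau\le t'\le t}a_{t'},\qquad\ell\le L,\quad t\ge\tau .
\end{equation}

\emph{Step 3: repeated attempts.} Let $N=\lfloor\sqrt L\rfloor$. For large $L$ we have $\ell_0+NR\le L$, so \eqref{round} can be iterated $N$ times, starting from $\ell_0$. At the end we use $\osc_L\le L\Lip$. For $t\ge N\tau$ we get
\[
\osc_{\ell_0}\Phi_t\le\bigl(L\exp(-NL^{-1/4})+CNL^{-2}\bigr)\max_{t-N\tau\le t'\le t}a_{t'} .
\]
The factor in parentheses tends to zero as $L\to\infty$. We fix $L$ so that it is at most $1/(4\sqrt{C_1})$. With $T=N\tau+s_0$, inequality \eqref{asf} gives
\[
a_t\le\tfrac12\max_{t-T\le t'\le t-s_0}a_{t'},\qquad t\ge T .
\]
By induction and \eqref{lipgrowth}, $a_t\le C2^{-t/T}$ for all integers $t\ge0$.

\emph{Step 4: conclusion.} Let $\Phi\in\clL_S$, so that $\Lip\Phi\le1$. Let $t\ge1$ be an integer and $r=(b+1)t$. We change $y_0$ into $y_0'$ first on $S^r$ and then off $S^r$. Using \eqref{speed} for the second change, we obtain
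\[
|\Phi_t(y_0)-\Phi_t(y_0')|\le|S^r|a_t+C|S|\rme^{-t}\le C|S|\bigl(t2^{-t/T}+\rme^{-t}\bigr).
\]
Since $\sup P_t\Phi-\inf P_t\Phi$ is nonincreasing in $t$ and at most $|S|$, this proves \eqref{mix} for all real $t\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{sS:proof}
A superscript $\circ$ will refer to the system with $(A,f,Q)=(\nu\Id,-\nabla V,\Id)$. By Theorem~\ref{T:white} below, $D^\circ(t)\le C^\circ\rme^{-\gamma_0t}$ for all integers $t\ge0$. Put $C_0=2C^\circ\rme^{\gamma_0}$ and let $T_*$ be given by Theorem~\ref{T:crit}. It is the same for all $M\ge M_0$ and all $\varepsilon_0$-close pairs. By Lemma~\ref{L:approx} below,
\[
D(t)\le\tfrac12C_0\rme^{-\gamma_0t}+C(T_*)\bigl(M^{-1/2}+\varepsilon\bigr)^{1/2},\qquad t=1,\dots,T_* .
\]
Thus \eqref{hyp} holds for $M\ge M_*$ and $\varepsilon\le\varepsilon_*$, with suitable $M_*\ge M_0$ and $\varepsilon_*\in(0,\varepsilon_0]$. This gives \eqref{mix}.

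The metric $\sum_k2^{-|k|}\min\{1,|y-y'|_k\}$ is complete on $\clX$. A function that is $1$-Lipschitz for it lies within $C2^{-N}$ of an element of $\clL_{[-N,N)}$. By \eqref{mix} and the Markov property, $\Law y(t)$ is therefore Cauchy, as $t\to\infty$, in the associated Kantorovich distance. Its limit $\pi$ is invariant because $P_t$ preserves continuity. Integrating \eqref{mix} in $y_0'$ against any invariant measure gives \eqref{main-time} for that measure. Since the classes $\clL_S$ determine measures, $\pi$ is unique.

For \eqref{main-space} we may assume that $\Phi(0)=\Psi(0)=0$. Then $|\Phi|\le|S|$, $|\Psi|\le|S'|$, and $\Phi\Psi/(|S|+|S'|)\in\clL_{S\cup S'}$. Let $r=\lfloor\dist(S,S')/2\rfloor$, which we may assume positive, let $t=r/(b+1)$, and let $y_0=0$. In $\Phi(y(t))$, replace the noise off $S^r$ by an independent copy. In $\Psi(y(t))$, replace the noise off $(S')^r$ by another one. The resulting variables are independent. By \eqref{speed}, the covariance of $\Phi(y(t))$ and $\Psi(y(t))$ is thus at most $C|S||S'|\rme^{-t}$ in modulus. Applying \eqref{main-time} to $\Phi$, $\Psi$, and $\Phi\Psi$, and decreasing $\gamma$, we obtain \eqref{main-space}.\hfill\qed

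\section{The white-noise limit}\label{S:white}
In this section constants depend on $(n,\nu,V,\sigma,\Lambda)$.

\begin{theorem}\label{T:white}
There are $C^\circ,\gamma_0>0$ such that $D^\circ(t)\le C^\circ\rme^{-\gamma_0t}$ for all integers $t\ge0$.
\end{theorem}

\subsection{Bounded intervals}
For a bounded interval $J$ with $|J|\ge1$, consider
\begin{equation}\label{robin}
\rmd y=(\nu y_{xx}-\nabla V(y))\,\rmd t+\sigma\,\rmd W\quad\text{in }J,\qquad\partial_{\mathbf n}y+y=0\quad\text{on }\partial J,
\end{equation}
with transition probabilities $P^J_t(y_0,\cdot)$ on $L^2(J,\R^n)$. We recall the standard facts on this gradient system; see~\cite{Fu,DP}. It is reversible with respect to the Gibbs measure which, in the variable $w=\sqrt{2\nu}\,y/\sigma$, reads
\begin{equation}\label{gibbs}
\mu_J(\rmd w)\propto\exp\Bigl(-\int_JG(w(x))\,\rmd x\Bigr)\mathcal N_J(\rmd w),\qquad
G(a)\coloneqq\tfrac2{\sigma^2}V\bigl(\tfrac{\sigma a}{\sqrt{2\nu}}\bigr)-\tfrac12|a|^2 .
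\end{equation}
Here $\mathcal N_J$ is the law of the stationary Ornstein--Uhlenbeck process $\rmd w=-w\,\rmd x+\rmd B$ on $J$. Its covariance operator is the inverse of $1-\partial_x^2$ with the boundary condition in \eqref{robin}. The Dirichlet form is the closure of $\nu\int|\nabla g|^2\rmd\mu_J$ from smooth cylinder functions, where $\nabla$ is the $L^2(J)$-gradient in $w$.

\begin{lemma}\label{L:lsi}
There is $C$, independent of $J$, such that
\[
\Ent_{\mu_J}(g)\coloneqq\mu_J(g\log g)-\mu_J(g)\log\mu_J(g)\le C\mu_J\bigl(|\nabla g|^2/g\bigr)
\]
for every smooth bounded cylinder function $g$ with bounded gradient and $\inf g>0$.
\end{lemma}

The proof is in the Appendix. A logarithmic Sobolev inequality implies exponential decay of entropy~\cite[Thm.~5.2.1]{BGL}. Thus there is $c>0$, independent of $J$, such that
\begin{equation}\label{entdecay}
H(P_t^J(y_0,\cdot)\,|\,\mu_J)\le\rme^{-2c(t-2)}H(P_2^J(y_0,\cdot)\,|\,\mu_J),\qquad t\ge2 .
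\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:white}]
The difference $z$ of two solutions of \eqref{robin} with the same noise satisfies
\[
\tfrac12\ddt|z|_{L^2(J)}^2\le K|z|_{L^2(J)}^2-(K|J|)^{-1}|z|_{L^2(J)}^4 .
\]
Hence $|z(1)|_{L^2(J)}^2\le C|J|$ for all initial states. For $t\in(1,2)$ we add the control $-(K+\frac1{2-t})z$ to the solution issued from $y_0'$. Then $|z(t)|_{L^2(J)}\le(2-t)|z(1)|_{L^2(J)}$. So $z(2)=0$, and the squared norm of the control is at most $C|J|$. Girsanov's theorem gives $H(P_2^J(y_0,\cdot)\,|\,P_2^J(y_0',\cdot))\le C|J|$. Integrating $y_0'$ against $\mu_J$ and using the convexity of $H$, we get $H(P_2^J(y_0,\cdot)\,|\,\mu_J)\le C|J|$. By \eqref{entdecay} and Pinsker's inequality, any two of the measures $P_t^J(y_0,\cdot)$ are within $C|J|\rme^{-ct}$ in total variation.

Now let $S$ be finite, let $t\ge2$ be an integer, and let $r=(b+1)t$. On each component $J$ of $S^r$ we solve \eqref{robin} with the restrictions of $y_0$ and $W$. We extend the result by zero and call it $\bar y$. Then $\bar y-y^\circ$ is an error off $(S^r)^{\rm c}$ which vanishes initially on $S^r$. Lemma~\ref{L:error} gives $d_S(\bar y(t),y^\circ(t))\le C|S|\rme^{-t}$. The components of $\bar y$ are independent. Hence the laws of $\bar y(t)$ for two initial states are within $C|S^r|\rme^{-ct}\le C|S|t\rme^{-ct}$ in total variation. A function in $\clL_S$ varies by at most $|S|$. Therefore $D^\circ(t)\le C(t\rme^{-ct}+\rme^{-t})$.
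\end{proof}

\subsection{Approximation over bounded times}

\begin{lemma}\label{L:approx}
For every $T>0$ there is $C(T)$ such that, if $Q$ has resolution $M$ and $(A,f)$ is $\varepsilon$-close with $\varepsilon\le\varepsilon_0$, then
\[
D(t+1)\le D^\circ(t)+C(T)\bigl(M^{-1/2}+\varepsilon\bigr)^{1/2},\qquad0\le t\le T .
\]
\end{lemma}

\begin{proof}
\emph{Moments.} By \eqref{K} and Young's inequality,
\[
f(v+Z)\cdot v\le-\tfrac1{2K}|v|^4+C(1+|Z|^4).
\]
We test the equation for $v$ with $\chi^4v$, where $\chi$ is as in the proof of Lemma~\ref{L:error}. For $e(t)=\E\int\chi^4|v|^2$ this gives
\begin{equation}\label{mom}
\dot e+c\,\E\int\chi^4\bigl(|v_x|^2+|v|^4\bigr)\le C(1+t).
\end{equation}
In particular $\dot e\le C-ce^2$ on $[0,1]$, so $\sup_k\E|y(1)|_k^2\le C$ for every $y_0\in\clX$.

We now reset the clock at time $1$. Let $y=v+Z$ and $y^\circ=v^\circ+Z^\circ$ both start from this random state and use the same $W$. Integrating \eqref{mom} for each of them, we obtain
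\begin{equation}\label{mom2}
\sup_k\E\int_0^T\!\!\int_{I_k}\bigl(|v_x|^2+|v_x^\circ|^2+|v|^4+|v^\circ|^4+|y|^4+|y^\circ|^4\bigr)\le C(T).
\end{equation}

\emph{The stochastic convolutions.} Let $p_s$ and $p_s^\circ$ be the kernels with Fourier transforms $\rme^{-s\xi^2A}$ and $\rme^{-s\xi^2\nu}\Id$. By Plancherel's theorem,
\[
\|p_s\|^2\le Cs^{-1/2},\qquad\|\partial_xp_s\|^2\le Cs^{-3/2},\qquad\|p_s-p_s^\circ\|^2\le C\varepsilon^2s^{-1/2}.
\]
By the It\^o isometry and Lemma~\ref{L:poinc}, the Gaussian field $\zeta=Z-Z^\circ$ satisfies, for $t\le T$,
\begin{equation}\label{zeta}
\E|\zeta(t,x)|^2\le C\int_0^T\bigl(\min\{s^{-1/2},M^{-2}s^{-3/2}\}+\varepsilon^2s^{-1/2}\bigr)\rmd s\le C(T)\eta^2,
\end{equation}
where $\eta\coloneqq M^{-1/2}+\varepsilon$. Hence also $\E|\zeta(t,x)|^4\le C(T)\eta^4$.

\emph{The remainders.} Let $z=v-v^\circ=y-y^\circ-\zeta$. It solves
\[
z_t=Az_{xx}+(A-\nu\Id)v^\circ_{xx}+f(y)+\nabla V(y^\circ),\qquad z(0)=0 .
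\]
By \eqref{K} and $\varepsilon$-closeness,
\[
(f(y)+\nabla V(y^\circ))\cdot z\le2K(|z|^2+|\zeta|^2)+C(1+|y|^3+|y^\circ|^3)(|\zeta|+\varepsilon|z|).
\]
We test with $\rho^2z$, where $\rho=\rme^{-|x-k|}$; this is justified by \eqref{mom2}. After Young's inequality, the two second-order terms contribute at most $C\|\rho z\|^2+C\varepsilon^2\|\rho v_x^\circ\|^2$. H\"older's inequality, \eqref{mom2}, \eqref{zeta}, and Gronwall's inequality then give $\E\|\rho z(t)\|^2\le C(T)\eta$. Consequently $\E\,d_S(y(t),y^\circ(t))\le C(T)|S|\eta^{1/2}$.

In terms of the original clock, this says that $|P_{t+1}\Phi-P_1P_t^\circ\Phi|\le C(T)|S|\eta^{1/2}$ on $\clX$ for $\Phi\in\clL_S$. The function $P_1P_t^\circ\Phi$ varies by at most $|S|^2D^\circ(t)$, which completes the proof.
\end{proof}

\section{Concluding remarks}
For Schl\"ogl and weakly dispersive Ginzburg--Landau equations on the line, and for any given noise intensity, finitely many independent noise sources per unit length produce a unique statistical equilibrium. By uniqueness, this equilibrium inherits the symmetries of the equation and of the noise. In particular, the Allen--Cahn equation with the noise of Example~\ref{Ex:conv} and $M\ge M_*$ has no spontaneous magnetization.

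Theorem~\ref{T:crit} needs no gradient structure, and its threshold $M_0$ does not depend on $\sigma$. Closeness to white noise was used only to verify \eqref{hyp}. We do not know whether \eqref{hyp} holds for a fixed $M$ and all $\sigma>0$, or for strong dispersion. The relocation argument is one-dimensional, since it uses that an interval has only two boundary points.

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{subsection}{0}\setcounter{equation}{0}

\subsection{Proof of Lemma~\ref{L:lsi}}
We bound the covariance of all tilts of $\mu=\mu_J$, and then use the localization argument of Chen and Eldan~\cite{CE}; see also~\cite{BD}. The covariance bound combines reflection coupling~\cite{Eb} with the propagation of convexity up to a Lipschitz term, in the spirit of~\cite{Co}. Let $J=(0,L)$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(J,\R^n)$.

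By \eqref{V}, we can write $G=G_1+G_2$ with $G_1$ convex and $G_2\in C_c^\infty(\R^n)$. Indeed, take $G_2(a)=-N|a|^2\chi(a/R)$, with a smooth cutoff $\chi$ equal to one on the unit ball, and choose first $N$ and then $R$ large. Put $\kappa=\sup|\nabla G_2|$ and $t_1=\sup|\nabla^2G_2|$. For $t\ge0$ and smooth $h\colon[0,L]\to\R^n$, define the probability measure
\[
\mu^{t,h}(\rmd w)\propto\exp\bigl(\langle h,w\rangle-\tfrac t2\|w\|^2\bigr)\mu(\rmd w).
\]

\emph{Step 1: there is $\varkappa$, independent of $(J,t,h)$, such that}
\begin{equation}\label{cov}
\operatorname{Var}_{\mu^{t,h}}\langle\varphi,w\rangle\le\varkappa\|\varphi\|^2\qquad\text{for all }\varphi\in L^2(J,\R^n).
\end{equation}
The tilt replaces $G_1$ by $\widetilde G_1(x,a)=G_1(a)+\frac t2|a|^2-h(x)\cdot a$, which is still convex in $a$ and bounded below. Let
\[
\psi(x,a)=\E_{\mathcal N_J}\Bigl[\exp\Bigl(-\int_x^L\bigl(\widetilde G_1(\xi,w(\xi))+G_2(w(\xi))\bigr)\rmd\xi\Bigr)\Bigm|w(x)=a\Bigr],
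\]
and let $\psi_1$ be the same expression without $G_2$. Both functions are positive and smooth, and $\psi_1(x,\cdot)$ is log-concave by Pr\'ekopa's theorem.

By Doob's transform, under the measure without $G_2$ the path $w$ is a diffusion with drift $-a+\nabla\log\psi_1(x,a)$ and unit noise. Two copies with the same noise, issued from $a$ and $a'$ at $x$, are at distance at most $\rme^{-(\xi-x)}|a-a'|$ at $\xi\ge x$. The ratio $\psi/\psi_1$ is the expectation of $\exp(-\int_x^LG_2)$ along this diffusion. Hence $\log(\psi/\psi_1)$ is $\kappa$-Lipschitz in $a$. So, under $\mu^{t,h}$, the path is a diffusion whose drift $F(x,a)=-a+\nabla\log\psi(x,a)$ satisfies
\[
(F(x,a)-F(x,a'))\cdot(a-a')\le-|a-a'|^2+2\kappa|a-a'| .
\]
Under reflection coupling, the distance $\varrho$ of two copies obeys $\rmd\varrho\le(2\kappa-\varrho)\rmd x+2\,\rmd B$ until it vanishes, with a scalar Brownian motion $B$. Let $k=\kappa+1$ and $\phi(\varrho)=\varrho+\rme^{4\kappa k}(1-\rme^{-k\varrho})$. Then $\varrho\le\phi(\varrho)\le C\varrho$, and
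\[
2\phi''+(2\kappa-\varrho)\phi'\le2\kappa-\varrho-2k\rme^{k(4\kappa-\varrho)}\le-\varrho/2\le-c\phi,
\]
as one sees by treating $\varrho\le4\kappa$ and $\varrho\ge4\kappa$ separately. Therefore the map $a\mapsto\E_{\mu^{t,h}}[w(\xi)\,|\,w(x)=a]$ is $C\rme^{-c(\xi-x)}$-Lipschitz.

The density $\rme^{-\Theta}$ of $w(x)$ is proportional to $\rme^{-|a|^2}\psi(x,a)$ times the analogue of $\psi$ for the interval $(0,x)$. Thus $\Theta-|a|^2$ is the sum of a convex function and a $2\kappa$-Lipschitz one. For independent samples $a,a'$ of this density, integration by parts gives
\[
2n=\E\bigl[(\nabla\Theta(a)-\nabla\Theta(a'))\cdot(a-a')\bigr]\ge\E\bigl[2|a-a'|^2-4\kappa|a-a'|\bigr].
\]
So $w(x)$ has bounded variance. With the Lipschitz bound above, we obtain $|\operatorname{Cov}(w(x),w(\xi))|\le C\rme^{-c|x-\xi|}$. Schur's test gives \eqref{cov}.

\emph{Step 2: two inequalities for the tilted measures.} For a probability measure $\varpi$, let $m(\varpi)$ be its mean, and let $m_g(\varpi)$ be the mean of $g\varpi/\varpi(g)$. Let $\varpi=\mu^{t,h}$. Applying \eqref{cov} to the tilts $h+s\varphi$, we get $\log\varpi(\rme^{\langle\varphi,w-m(\varpi)\rangle})\le\frac\varkappa2\|\varphi\|^2$ for smooth $\varphi$. The variational formula for entropy then gives
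\begin{equation}\label{stab}
\varpi(g)\,\|m_g(\varpi)-m(\varpi)\|^2\le2\varkappa\Ent_\varpi(g).
\end{equation}
If $t=t_1$, then $\varpi$ has a log-concave density with respect to $\mathcal N_J$, whose covariance operator is at most the identity. By the Bakry--\'Emery criterion~\cite[Cor.~5.7.2]{BGL} and finite-dimensional approximation,
\begin{equation}\label{BE}
\Ent_\varpi(g)\le\tfrac12\varpi\bigl(|\nabla g|^2/g\bigr).
\end{equation}

\emph{Step 3: localization.} Let $B$ now be a cylindrical Brownian motion in $L^2(J,\R^n)$, and put
\[
R_t(w)=\exp\bigl(\langle B_t,w\rangle-\tfrac t2\|w\|^2\bigr),\qquad N_t=\mu(R_t),\qquad X_t=\mu(gR_t),\qquad\mu_t=R_t\mu/N_t .
\]
Since $G$ has quartic growth, $\mu(\rme^{t\|w\|^2})<\infty$ for every $t$. Replace $B_t$ by its projections onto the first elements of a smooth orthonormal basis. The resulting densities converge to $R_t$ in $L^2(\Prob\otimes\mu)$, and hence almost surely in $L^2(\mu)$ along a subsequence. Therefore $\mu_t$ satisfies \eqref{stab} almost surely, and $\mu_{t_1}$ satisfies \eqref{BE}.

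The processes $N$ and $X$ are square integrable martingales with
\[
\rmd N=N\langle m(\mu_t),\rmd B\rangle,\qquad\rmd X=X\langle m_g(\mu_t),\rmd B\rangle,
\]
and $X/N$ takes values in $[\inf g,\sup g]$. Set
\[
e(t)\coloneqq\E\bigl[N_t\Ent_{\mu_t}(g)\bigr]=\mu(g\log g)-\E\bigl[X_t\log(X_t/N_t)\bigr].
\]
It\^o's formula and \eqref{stab} give
\[
\dot e=-\tfrac12\E\bigl[X_t\|m_g(\mu_t)-m(\mu_t)\|^2\bigr]\ge-\varkappa e .
\]
Finally, by \eqref{BE} and $\E R_{t_1}(w)=1$,
\[
\Ent_\mu(g)=e(0)\le\rme^{\varkappa t_1}e(t_1)\le\tfrac12\rme^{\varkappa t_1}\mu\bigl(|\nabla g|^2/g\bigr).
\]
The constant does not depend on $J$.\hfill\qed

\begin{thebibliography}{99}

\bibitem{AKR} B.~Azmi, K.~Kunisch, and S.~S. Rodrigues. Saturated feedback stabilizability to trajectories for the Schl\"ogl parabolic equation. arXiv:2111.01329, 2021.

\bibitem{AT} A.~Azouani and E.~S. Titi. Feedback control of nonlinear dissipative systems by finite determining parameters -- a reaction-diffusion paradigm. \emph{Evol. Equ. Control Theory} 3, 2014.

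\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem{BDW} R.~Bauerschmidt, B.~Dagallier, and H.~Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. Preprint, 2025.

\bibitem{Br} H.~Brezis. Semilinear equations in $\R^N$ without condition at infinity. \emph{Appl. Math. Optim.} 12, 1984.

\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. In \emph{Proc. 63rd IEEE Symposium on Foundations of Computer Science}, 2022.

\bibitem{Co} G.~Conforti. Weak semiconvexity estimates for Schr\"odinger potentials and logarithmic Sobolev inequality for Schr\"odinger bridges. \emph{Probab. Theory Related Fields} 189, 2024.

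\bibitem{CDR} N.~Crawford and W.~De Roeck. Stability of the uniqueness regime for ferromagnetic Glauber dynamics under non-reversible perturbations. \emph{Ann. Henri Poincar\'e} 19, 2018.

\bibitem{DP} G.~Da Prato. \emph{Kolmogorov Equations for Stochastic PDEs}. Birkh\"auser, 2004.

\bibitem{DHYZ} P.~Duch, M.~Hairer, J.~Yi, and W.~Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. Preprint, 2025.

\bibitem{DGR} A.~Dunlap, C.~Graham, and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382, 2021.

\bibitem{Eb} A.~Eberle. Reflection couplings and contraction rates for diffusions. \emph{Probab. Theory Related Fields} 166, 2016.

\bibitem{EH} J.-P. Eckmann and M.~Hairer. Invariant measures for stochastic partial differential equations in unbounded domains. \emph{Nonlinearity} 14, 2001.

\bibitem{Fu} T.~Funaki. Random motion of strings and related stochastic evolution equations. \emph{Nagoya Math. J.} 89, 1983.

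\bibitem{GMR} N.~Glatt-Holtz, J.~C. Mattingly, and G.~Richards. On unique ergodicity in nonlinear stochastic partial differential equations. \emph{J. Stat. Phys.} 166, 2017.

\bibitem{Ha} M.~Hairer. Exponential mixing properties of stochastic PDEs through asymptotic coupling. \emph{Probab. Theory Related Fields} 124, 2002.

\bibitem{HM} M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.

\bibitem{Ho} R.~Holley. Possible rates of convergence in finite range, attractive spin systems. \emph{Contemp. Math.} 41, 1985.

\bibitem{HS} R.~Holley and D.~Stroock. Uniform and $L^2$ convergence in one dimensional stochastic Ising models. \emph{Comm. Math. Phys.} 123, 1989.

\bibitem{Iw} K.~Iwata. An infinite dimensional stochastic differential equation with state space $C(\R)$. \emph{Probab. Theory Related Fields} 74, 1987.

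\bibitem{Li} J.-L. Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, 1969.

\bibitem{LXZ} Z.~Liu, S.~Xiang, and Z.~Zhang. Exponential mixing for the stochastic Allen--Cahn equation with localized white noise. arXiv:2605.06009, 2026.

\bibitem{NZ} V.~Nersesyan and M.~Zhao. Exponential mixing for the white-forced complex Ginzburg--Landau equation in the whole space. \emph{SIAM J. Math. Anal.} 56, 2024.

\bibitem{Od} C.~Odasso. Ergodicity for the stochastic complex Ginzburg--Landau equations. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42, 2006.

\bibitem{Ro} J.~Rougemont. Space-time invariant measures, entropy, and dimension for stochastic Ginzburg--Landau equations. \emph{Comm. Math. Phys.} 225, 2002.

\bibitem{Ze} B.~Zegarlinski. The strong decay to equilibrium for the stochastic dynamics of unbounded spin systems on a lattice. \emph{Comm. Math. Phys.} 175, 1996.

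\end{thebibliography}

\end{document}
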